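# Breaking the square-root barrier for Paley graphs in small characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a prime $p\equiv 1\pmod 4$. We prove that the Paley graph of non-square order $q=p^n$ has clique number $O_p(q^{\gamma_p})$ for an explicit $\gamma_p<1/2$; for example, $\gamma_5<0.4753$. More generally, in every fixed characteristic and odd degree, we obtain a power saving for sumsets contained in any proper multiplicative subgroup. In even degree we show that lines and circles over $\mathbb F_{\sqrt q}$ are the only obstructions to such a saving. We deduce the generalized Sárközy conjecture in every fixed characteristic. We also determine the second largest size of a maximal clique in Paley graphs of large square order in fixed characteristic.

## 1. Introduction

Throughout, $q=p^n$ with $p$ prime, and $H<\mathbb F_q^*$ is a subgroup of index $M\ge2$. Implied constants are absolute, and $\log$ is the natural logarithm. We study sets $A,B\subseteq\mathbb F_q$ with
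$$A-B\subseteq H\cup\{0\}.\tag{1}$$
For $q\equiv1\pmod4$, the Paley graph $\mathrm{Pal}(q)$ joins two elements of $\mathbb F_q$ when their difference is a nonzero square. Its cliques are the case $M=2$, $A=B$ of (1).

### Previous results

**Clique numbers.** The classical estimate $|\sum_{a,b}\chi(a-b)|\le\sqrt{q|A||B|}$ shows that (1) implies
$$\min(|A|,|B|)\le\sqrt q+1.\tag{2}$$
For prime $q$, Hanson and Petridis [HP] proved that the clique number satisfies $\omega(\mathrm{Pal}(q))\le\sqrt{q/2}+1$. Yip [Y1, Y2] extended their work to odd $n$, proving for example that $\omega(\mathrm{Pal}(q))\le\sqrt{q/2}+\sqrt{q/p}$. Bounds for generalized Paley graphs in terms of base-$p$ digits appear in [BCC].

For non-square $q$, the clique number of $\mathrm{Pal}(q)$ is expected to be polylogarithmic. Nevertheless, to our knowledge, no infinite family of Paley graphs was known to have clique number $o(\sqrt q)$. See [Ba] for a recent discussion of this square-root barrier.

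**Square order.** If $q=r^2$, then $\mathbb F_r$ is a clique of $\mathrm{Pal}(q)$. Blokhuis [Bl] proved that every clique of size $r$ is an $\mathbb F_r$-line. Baker, Ebert, Hemmeter and Woldar [BEHW] constructed maximal cliques of size $(r+1)/2$ for $r\equiv1\pmod 4$ and $(r+3)/2$ for $r\equiv 3\pmod4$. These are conjectured to be the second largest maximal cliques.

**Additive decompositions.** Sárközy [Sa] conjectured that the quadratic residues modulo a large prime are not of the form $A+B$ with $|A|,|B|\ge2$. Building on [HP], Kalmynin [K] proved this. Rudnev and Tyrrell [RT] then classified the decomposable proper subgroups of prime fields; see also [YY].

The *generalized Sárközy conjecture* asserts that, for fixed $M$ and all large prime powers $q$, the subgroup $H$ has no such decomposition. Shparlinski [Sh] showed that both summands would have order of magnitude $\sqrt q$, and Yip [Y3] excluded decompositions with three summands. The conjecture is recorded as open in [Co].

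### New results

**Theorem 1.** *Let $n$ be odd and suppose that (1) holds. Then*
$$\min(|A|,|B|)\le 2p^6e^{-n/240}\sqrt q .$$
*If $M=2$, then*
$$\min(|A|,|B|)\le 2p^6q^{\gamma_p},\qquad \gamma_p=\frac{1+3\theta}{3+5\theta}<\frac12,\qquad\theta=\log_p\frac{p+1}2 .$$

In particular, $\omega(\mathrm{Pal}(q))=O(q^{0.4753})$ as $q$ runs over the odd powers of $5$.

When $q=r^2$, a *line* is a set $c+\lambda\mathbb F_r$ and a *circle* is a set $c+\lambda\{z:z^{r+1}=1\}$, where $c\in\mathbb F_q$ and $\lambda\in\mathbb F_q^*$. In the next three theorems, $C$ is a sufficiently large absolute constant.

**Theorem 2.** *Let $n\ge C\log p$ be even. Suppose that (1) holds and that $|A|,|B|\ge e^{-n/1000}\sqrt q$. Then some line or circle contains all but $O(\log q)$ elements of $A\cup B$.*

**Theorem 3.** *Let $n\ge C\log p$ and $M\le e^{n/2000}$. If $A+B\subseteq H$ and $|A|,|B|\ge2$, then*
$$|A+B|\le\left(\tfrac34+o(1)\right)|H|,$$
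*uniformly as $n\to\infty$. In particular, the generalized Sárközy conjecture holds in every fixed characteristic.*

**Theorem 4.** *Let $p$ be odd, let $n\ge C\log p$ be even, and write $q=r^2$. A clique of $\mathrm{Pal}(q)$ not contained in a line has at most $(r+1)/2$ elements if $r\equiv1\pmod4$, and at most $(r+3)/2$ elements if $r\equiv3\pmod4$.*

The constant $3/4$ in Theorem 3 is attained with $M=|A|=2$, and Theorem 4 is sharp by [BEHW]. Our method needs $n$ to be large compared with $\log p$, so it gives nothing new for prime fields.

### The idea

Take $M=2$, and suppose that $|A|$ and $|B|$ are close to $\sqrt q$. Consider the functions $z_i(a)=a^{p^i}$ on $A$, indexed by $i\in\mathbb Z/n\mathbb Z$. For an interval $I$ of indices, let $W(I)$ and $P(I)$ be the spaces of polynomials in $(z_i)_{i\in I}$ with individual degrees at most $(p-1)/2$ and $p-1$, respectively.

These spaces behave very differently under multiplication. The space $W(I)^2=P(I)$ is exponentially larger than $W(I)$. On the other hand, $P(I)^2$ is at most twice as large as $P(I)$, because $z_{i+1}=z_i^p$.

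Cut the cycle of indices into four consecutive quarters $I,J,I',J'$. Condition (1) essentially gives $W(I')W(J')\subseteq W(I)W(J)$. It follows that $E=P(I)W(J')$ barely grows when multiplied by $V=P(I)W(I')$. By a linear Plünnecke inequality, $V^2$ is then not much larger than $E$, which has dimension about $q^{(1+\theta)/4}$.

However, $V^2\supseteq P(I)P(I')$ contains about $q^{1/2}$ monomials in just two Frobenius conjugates. These must be linearly dependent, so $A$ essentially lies on a plane curve of unexpectedly small degree. For odd $n$ this contradicts Bézout's theorem.

Sections 2–4 prove Theorem 1. Sections 5–6 prove the other theorems, using in addition the Riemann hypothesis for curves.

## 2. Three lemmas

Let $\mathbb K=\overline{\mathbb F}_p$. For subspaces $E,V$ of a commutative $\mathbb K$-algebra, $EV$ denotes the span of all products of an element of $E$ and an element of $V$. We write $V^2=VV$.

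### A linear Plünnecke inequality

The following proof is Petridis's argument [P] with dimensions in place of cardinalities. Linear versions of Plünnecke's inequalities were developed by Lecouvey [L].

**Lemma 5.** *Let $E\ne0$ and $V$ be finite-dimensional subspaces of a commutative $\mathbb K$-algebra. There is a nonzero $f\in E$ with*
$$\dim(fV^2)\le\frac{(\dim EV)^2}{\dim E}.$$

*Proof.* Choose a nonzero subspace $F\subseteq E$ minimizing $\kappa=\dim FV/\dim F$. Let $v_1,\dots,v_s$ be a basis of $V$. Put $V_i=\langle v_1,\dots,v_i\rangle$ and $F_i=\{f\in F:fv_i\in FV_{i-1}\}$. Then
$$\dim FV_i-\dim FV_{i-1}=\dim F-\dim F_i .$$
Multiplication by $v_i$ maps $FV$ onto $FVV_i/FVV_{i-1}$, and its kernel contains $F_iV$. Since $\dim F_iV\ge\kappa\dim F_i$, we get
$$\dim FVV_i-\dim FVV_{i-1}\le\dim FV-\dim F_iV\le\kappa(\dim F-\dim F_i).$$
Summing over $i$ gives
$$\dim FV^2\le\kappa\dim FV=\kappa^2\dim F\le(\dim EV)^2/\dim E.$$
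Any nonzero $f\in F$ will do. ∎

### A twisted Bézout bound

Put $\sigma=p^{\lceil n/2\rceil}$. Let $\varepsilon=p$ if $n$ is odd and $\varepsilon=1$ if $n$ is even, so that $a^{\sigma^2}=a^\varepsilon$ for $a\in\mathbb F_q$. For $G\in\mathbb K[x,y]$, let $G^{(\sigma)}$ be obtained by raising each coefficient to the power $\sigma$, and set
$$G^*(x,y)=G^{(\sigma)}(y,x^\varepsilon).$$
Call an irreducible polynomial $G$ *real* if $G\mid G^*$. For $p=2$ and odd $n$, a bound of the following kind appears in [BGT, Lemma B.1].

**Lemma 6.**

1. *Suppose that $R\ne0$ has bidegree $(D_1,D_2)$ and no real irreducible factor. Then $R(a,a^\sigma)=0$ has at most $D_1^2+\varepsilon D_2^2$ solutions $a\in\mathbb F_q$.*
2. *If $n$ is odd, there are no real irreducible polynomials. If $n$ is even, a real irreducible $G$ is a scalar multiple of $G^*$ and has bidegree $(D,D)$ for some $D\ge1$.*

*Proof.* (1) Bidegrees add under multiplication, so we may assume that $R$ is irreducible. We have $R^*(a,a^\sigma)=R(a,a^\sigma)^\sigma$, so every solution gives a common zero of $R$ and $R^*$. These polynomials are coprime, and $R^*$ has bidegree $(\varepsilon D_2,D_1)$. Now apply Bézout's theorem on $\mathbb P^1\times\mathbb P^1$.

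(2) Let $G$ be real, of bidegree $(D_1,D_2)$. The map $(x,y)\mapsto(y,x^\varepsilon)$ is a Zariski homeomorphism of $\mathbb K^2$, so the zero set of $G^*$ is irreducible. Hence $G^*=cG^k$ for some $c\in\mathbb K^*$ and $k\ge1$. Comparing bidegrees gives $\varepsilon D_2=kD_1$ and $D_1=kD_2$, so $\varepsilon=k^2$. Thus $\varepsilon=k=1$ and $D_1=D_2$. ∎

### Digits

To treat all subgroups at once, we use a random exponent that annihilates $H$. Choose $j$ uniformly from $\{1,\dots,M-1\}$ and write
$$\frac{j(q-1)}M=\sum_{i=0}^{n-1}d_ip^i,\qquad0\le d_i\le p-1 .$$
Extend $(d_i)$ to all $i\in\mathbb Z$ with period $n$. Then $j/M=\sum_{i<0}d_ip^i$. Replacing $j$ by $pj\bmod M$ shifts the sequence, and replacing $j$ by $M-j$ replaces each $d_i$ by $p-1-d_i$. The law of $(d_i)$ is therefore invariant under both operations.

For odd $p$, put $d_i^+=\min(2d_i,p-1)$. For $p=2$, put $d_i^+=2$ if $(d_i,d_{i+1})=(1,0)$, and $d_i^+=d_i$ otherwise. In both cases $d_i\le d_i^+\le2d_i$, and for every finite interval $I$,
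$$\text{the sums }\ \sum_{i\in I}k_ip^i\ \text{ with integers }0\le k_i\le d_i^+\ \text{ are distinct.}\tag{3}$$
For $p=2$ this holds because $d_i^+=2$ forces $d_{i+1}^+=0$. Define
$$\theta=\mathbb E\log_p(d_0+1)=\mathbb E\log_p(p-d_0),\qquad\eta=\mathbb E\log_p\frac{d_0^++1}{d_0+1}.$$
If $M=2$, there is no randomness: $d_i=(p-1)/2$, the number $\theta$ is as in Theorem 1, and $\eta=1-\theta$.

**Lemma 7.** *We have $\theta\ge\frac12$, $\theta+\eta\le1$ and $\eta\ge1/(15\log p)$. For fixed $i$, the least $m\ge0$ with $d_{i+m}\ne p-1$ satisfies $\mathbb E m\le1$.*

*Proof.* The first claim follows from $(d_0+1)(p-d_0)\ge p$. The second is clear for odd $p$. For $p=2$ we have $\theta=\frac12$ and $\eta\le\frac12\log_2\frac32$.

The interval $[M/3,2M/3]$ contains $M+1-2\lceil M/3\rceil\ge(M-1)/3$ integers. So $j/M\in[\frac13,\frac23]$ with probability at least $\frac13$.

If $p$ is odd, then on this event $d_{-1}=\lfloor pj/M\rfloor$ satisfies $1\le d_{-1}<2p/3$. This implies $(d_{-1}^++1)/(d_{-1}+1)\ge\frac54$. Hence $\eta\log p\ge\frac13\log\frac54>\frac1{15}$.

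If $p=2$, then $M$ is odd, and by symmetry $j/M\in[\frac13,\frac12)$ with probability at least $\frac16$. On that event $(d_{-2},d_{-1})=(1,0)$. Hence $\eta\log2\ge\frac16\log\frac32>\frac1{15}$.

Finally, the two invariances give, for $k\geq1$,
$$\Pr(m\ge k)=\Pr(d_{-1}=\dots=d_{-k}=0)=\Pr(jp^k\le M-1)\le p^{-k}.$$
Summing over $k$ gives $\mathbb E m\le1$. ∎

## 3. Large solutions of (1) lie on curves

**Proposition 8.** *Suppose that (1) holds and that $|A|,|B|>p^t$, where $t\le n/2$ is an integer. Put $g=\lfloor n/2\rfloor-t$. Let $u\ge v\ge0$ be integers such that $u+v=t-4$ and*
$$\eta v\ge(1+3\theta)g+12.\tag{4}$$
*Then there is a nonzero $R\in\mathbb K[x,y]$ with $\deg_xR<p^u$ and $\deg_yR<2p^v$ such that $R(a,a^\sigma)\neq0$ for fewer than $p^t$ elements $a\in A$.*

*Proof.* For $h\in\mathbb F_q$ and $i\in\mathbb Z$, write $h_i=h^{p^{\,i\bmod n}}$. We work in the algebra of functions $A\to\mathbb K$. Let $z_i$ be the injective function $a\mapsto a_i$, so that $z_{i+1}=z_i^p$ and $z_{i+n}=z_i$.

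For an interval $I$ of integers, let $W(I)$, $\overline W(I)$ and $P(I)$ be the spans of the monomials $\prod_{i\in I}z_i^{k_i}$ subject to
$$0\le k_i\le d_i,\qquad 0\le k_i\le p-1-d_i,\qquad0\le k_i\le p-1,$$
respectively. Each of these spaces contains the constants. Put
$$w(I)=\prod_{i\in I}(d_i+1),\qquad\overline w(I)=\prod_{i\in I}(p-d_i).$$
Steps 1 and 2 hold for every value of the random integer $j$. We choose $j$ in Step 3.

**Step 1: an inclusion of function spaces.** Let $S=[-t,0)$ and $T=[0,n-t)$. Let $m\ge0$ be least with $d_{m-t}\ne p-1$. We claim that there is a subspace $Z$ with $\dim Z\le p^m$ such that
$$W(S)\subseteq Z\cdot\langle1,z_0\rangle\,\overline W(T).\tag{5}$$

For $h\in H$ we have $\prod_{i\in S\cup T}h_i^{d_i}=h^{j(q-1)/M}=1$. Also $\prod_{i\in T}h_i^{p-1}=h_{-t}/h_0$, by telescoping. Therefore
$$h_{-t}\prod_{i\in S}h_i^{d_i}=h_0\prod_{i\in T}h_i^{p-1-d_i},$$
and this identity also holds for $h=0$. Put $\nu=1+\sum_{i=0}^{t-1}d_{i-t}p^i\le p^t$. Substituting $h=a-b$ shows that
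$$(z_{-t}-b_{-t})^\nu\in\langle1,z_0\rangle\overline W(T)\qquad\text{for every }b\in B.$$
Since $|B|\ge\nu+1$, inverting a Vandermonde matrix gives
$$\binom\nu k z_{-t}^k\in\langle1,z_0\rangle\overline W(T)\qquad(0\le k\le\nu).$$

Suppose that $m<t$. For $m\le i<t$, the $i$th base-$p$ digit of $\nu$ is at least $d_{i-t}$. By Lucas's theorem, $\binom\nu k\ne0$ in $\mathbb K$ whenever each digit of $k$ is at most the corresponding digit of $\nu$. Hence $W([m-t,0))\subseteq\langle1,z_0\rangle\overline W(T)$, and (5) holds with $Z=W([-t,m-t))$. If $m\ge t$, take $Z=W(S)$.

**Step 2: small growth.** Put $\ell=u+g$. By (4) we have $v\ge g$, so $v\le\ell\le t$. Define
$$I=[0,\ell),\qquad J=[\ell,n-t),\qquad I'=[-t,v-t),\qquad J'=[\ell-t,0).$$
Then $I$ and $J$ partition $T$, while $I'$ and $J'$ are disjoint subsets of $S$. Let
$$E=P(I)W(J'),\qquad V=P(I)W(I').$$

The set $J'\cup I$ is an interval of length $t$. So $E$ is spanned by $p^\ell w(J')$ powers of $z_{\ell-t}$, with distinct exponents less than $p^t$. Since $|A|>p^t$, we have
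$$\dim E=p^\ell w(J'),$$
and every nonzero element of $E$ has fewer than $p^t$ zeros on $A$.

By (5),
$$EV\subseteq P(I)^2W(S)\subseteq Z\cdot\Big(\langle1,z_0\rangle P(I)^2\,\overline W(I)\Big)\cdot\overline W(J).$$
The space in parentheses consists of polynomials in $z_0$ of degree less than $3p^\ell$. Thus $\dim EV\le3p^{\ell+m}\overline w(J)$. Lemma 5 now gives a nonzero $f\in E$ with
$$\dim(fV^2)\le N_1:=\frac{9\,p^{\ell+2m}\,\overline w(J)^2}{w(J')}.\tag{6}$$

**Step 3: counting monomials.** The space $P(I)$ contains $z_g^k$ for $0\le k<p^u$. The space $W(I')^2$ contains $z_{-t}^{k'}$ whenever $k'=\sum_{i=0}^{v-1}k_ip^i$ with $0\le k_i\le d_{i-t}^+$. By (3), these exponents $k'$ are distinct, and they are less than $2p^v$. So $z_g^kz_{-t}^{k'}\in V^2$ for
$$N_2:=p^u\prod_{i\in I'}(d_i^++1)$$
distinct pairs $(k,k')$.

We compare $N_1$ and $N_2$ on average. First,
$$\mathbb E\log_pN_2=u+(\theta+\eta)v .$$
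Next, since $2n\le4(t+g)+2$ and $\ell=t-4-v+g$, we have
$$2|J|-|J'|=2n-3t-\ell\le v+3g+6 .$$
Together with Lemma 7, this gives
$$\mathbb E\log_pN_1\le\log_p9+u+g+2+\theta(v+3g+6)<u+\theta v+(1+3\theta)g+12 .$$
By (4), some value of $j$ has $N_2>N_1$. Fix this value and the corresponding $f$.

By (6), there is a nonzero polynomial $R_0$ with $\deg_xR_0<p^u$ and $\deg_yR_0<2p^v$ such that $f\cdot R_0(z_g,z_{-t})=0$. Since $n-t=g+\lceil n/2\rceil$, we have
$$R_0(z_g,z_{-t})(a)=R_0\big(a^{p^g},(a^\sigma)^{p^g}\big)=R(a,a^\sigma)^{p^g},$$
where $R$ is obtained by taking $p^g$th roots of the coefficients of $R_0$. Hence $R(a,a^\sigma)=0$ whenever $f(a)\ne0$. As $f$ has fewer than $p^t$ zeros, the proof is complete. ∎

## 4. Proof of Theorem 1

Let $N=\min(|A|,|B|)$. We may assume that $N>2p^6$. Let $t$ be the largest integer with $2p^t\le N$. Then $6\le t\le n/2$ by (2). Put
$$u=\lceil t/2\rceil-2,\qquad v=\lfloor t/2\rfloor-2.$$

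If (4) held, Proposition 8 would give a nonzero $R$ for which $R(a,a^\sigma)=0$ has more than $p^t$ solutions. But $n$ is odd, so Lemma 6 bounds the number of solutions by
$$p^{2u}+4p^{2v+1}\le5p^{t-3}<p^t .$$
Thus (4) fails, and so
$$\eta\,\frac{t-5}2<(1+3\theta)\Big(\frac{n-1}2-t\Big)+12 .$$
Since $\eta\le\frac12\le\theta$, this gives $(2+6\theta+\eta)t<(1+3\theta)n+24$. Therefore
$$t<\gamma n+5,\qquad\text{where }\ \gamma=\frac{1+3\theta}{2+6\theta+\eta},$$
and $N<2p^{t+1}<2p^6q^\gamma$.

If $M=2$, then $\eta=1-\theta$ and $\gamma=\gamma_p$. In general, Lemma 7 gives
$$\frac12-\gamma=\frac\eta{2(2+6\theta+\eta)}\ge\frac\eta{16}\ge\frac1{240\log p},$$
so $q^\gamma\le e^{-n/240}\sqrt q$. ∎

## 5. Fields of square order

In this section $q=r^2$, so $\sigma=r$.

### Points on a real curve

Let $G$ be a real irreducible polynomial of bidegree $(D,D)$, and put
$$\Gamma_G=\{a\in\mathbb F_q:G(a,a^r)=0\}.$$
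Fix $\tau\in\mathbb F_q\setminus\mathbb F_r$ and substitute $x=\xi+\tau\zeta$, $y=\xi+\tau^r\zeta$. In the coordinates $\xi,\zeta$, the operation $G\mapsto G^*$ raises each coefficient to the power $r$. After scaling, we may therefore assume that $G\in\mathbb F_r[\xi,\zeta]$ and $G^*=G$. Then $\Gamma_G$ is identified with the set of $\mathbb F_r$-points of the affine curve $G=0$.

Let $\mathcal X$ be the smooth projective model of this curve over $\mathbb F_r$. The functions $x,y$ have degree $D$ on $\mathcal X$. The genus of $\mathcal X$ and the number of singular points of the affine curve are both at most $(D-1)^2$.

If $D=1$, then $G=\alpha xy+\beta x+\beta^ry+\delta$ with $\alpha,\delta\in\mathbb F_r$ and $\beta\in\mathbb F_q$. In this case $\Gamma_G$ is a line if $\alpha=0$, and a circle otherwise.

**Lemma 9.** *Let $b_1,\dots,b_L\in\mathbb F_q$, where $L\ge1$. Suppose that for each $i$ there is a point $Q_i\in\mathcal X(\mathbb K)$ at which*

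- *$x-b_i$ has order $\pm1$;*
- *the functions $y-b_k^r$ for $k\ge i$, and $x-b_k$ for $k>i$, have order $0$.*

*Then for every coset $H'$ of $H$,*
$$\#\{a\in\Gamma_G:\ a-b_i\in H'\cup\{0\}\text{ for all }i\}\le rM^{-L}+O\big(D(D+L)\sqrt r\big).$$

*Proof.* We use Weil's bound in the following form [De]. Let $U$ be a smooth projective geometrically irreducible curve of genus $g_0$ over $\mathbb F_r$, with $s$ geometric points removed. If a tame lisse rank-one sheaf of finite order on $U$ is geometrically nontrivial, then the sum of its trace function over $U(\mathbb F_r)$ has modulus at most $(2g_0-2+s)\sqrt r$.

Let $U\subset\mathcal X$ be the complement of the zeros and poles of all the functions $x-b_i$ and $y-b_i^r$. Then $s\le2D(L+1)$. Each pair $(x-b_i,\,y-b_i^r)$ defines an $\mathbb F_r$-morphism from $U$ to the torus $\mathrm{Res}_{\mathbb F_q/\mathbb F_r}\mathbb G_m$, whose group of rational points is $\mathbb F_q^*$.

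Let $\chi_1,\dots,\chi_L$ be characters of $\mathbb F_q^*/H$. Pulling back the Lang torsor of the torus gives a tame rank-one sheaf on $U$ with trace function $\prod_i\chi_i(x-b_i)$. Over $\mathbb F_q$, it is the tensor product of the Kummer sheaves
$$\mathcal L_{\chi_i}\big((x-b_i)(y-b_i^r)^r\big).$$
If $i$ is least with $\chi_i\ne1$, this tensor product is ramified at $Q_i$. Hence, unless all the characters are trivial,
$$\sum_{Q\in U(\mathbb F_r)}\prod_i\chi_i(x(Q)-b_i)=O\big(D(D+L)\sqrt r\big).$$
If all are trivial, the sum is at most $r+O(D^2\sqrt r)$.

Apart from the singular points and the $b_i$, every $a\in\Gamma_G$ equals $x(Q)$ for some $Q\in U(\mathbb F_r)$. The lemma follows by orthogonality of characters. ∎

### Proof of Theorem 2

Let $t$ be the largest integer with $np^t\le e^{-n/1000}\sqrt q$. Put
$$g=\frac n2-t,\qquad v_0=\Big\lceil\frac{4g+12}\eta\Big\rceil,\qquad v_1=\lfloor t/2\rfloor-2 .$$
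Then $g\log p\le n/1000+\log(np)$, and Lemma 7 gives $v_0\le0.06n+O(\log(np))$. For large $C$ we therefore have
$$t\ge0.498n,\qquad v_0\le0.07n\le v_1 .$$

**Step 1: a real curve of small degree.** For each $v_0\le v\le v_1$, Proposition 8 gives a polynomial $R_v$ with $\deg_xR_v<p^{t-4-v}$ and $\deg_yR_v<2p^v$. Identify $a\in A$ with the point $(a,a^r)$, and discard the following points of $A$.

- For each $v$, the points where $R_v\ne0$. There are fewer than $p^t$ of these.
- For each $v<v_1$, the zeros of $R_v$ that lie on an irreducible factor of $R_{v+1}$ not dividing $R_v$. By Bézout's theorem, there are at most $2p^{t-3}+2p^{t-5}<p^t$ of these.
- The points on non-real irreducible factors of $R_{v_1}$. By Lemma 6, there are at most $p^{t-3}+4p^{t-4}<p^t$ of these.

We have discarded at most $2v_1p^t\le np^t/2$ points, so at least $p^t$ remain. Each remaining point lies on a real irreducible factor of $R_{v_1}$. By downward induction on $v$, that factor divides $R_{v_0}$.

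Every real irreducible factor has positive degree in $y$, and $\deg_yR_{v_0}<2q^{0.07}$. So some real irreducible $G$, of bidegree $(D,D)$, satisfies
$$D\le2q^{0.07},\qquad|A\cap\Gamma_G|\ge\tfrac12q^{0.428}.\tag{7}$$

**Step 2: the curve is a line or a circle.** Call $b\in\mathbb F_q$ *good* if $G(b,y)$ has a simple root $y_b\ne b^r$. In that case $(b,y_b)$ is a smooth point of the curve, at which $x-b$ has order $1$ and $y-b^r$ has order $0$.

Let $L=\lceil\log_2r\rceil$, and suppose that $B$ has at least $2L$ good elements. Select $b_1,\dots,b_L$ from them in turn. After choosing $b_i$, remove $b_i$ and the at most one element $b$ with $b^r=y_{b_i}$. Then Lemma 9 applies with $Q_i=(b_i,y_{b_i})$, and gives
$$|A\cap\Gamma_G|=O(q^{0.39}\log q).$$
This contradicts (7). So $B$ has fewer than $2L$ good elements.

We have $\partial G/\partial y\ne0$. Otherwise $G=G^*$ would give $\partial G/\partial x=0$ as well, and $G$ would be a $p$th power. The discriminant and the leading coefficient of $G$ with respect to $y$ are thus nonzero polynomials in $x$, whose degrees sum to at most $2D^2$. So, for all but at most $2D^2$ values of $b$, the polynomial $G(b,y)$ has $D$ distinct roots.

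If $D\ge2$, all such $b$ are good. This gives $|B|\le2L+2D^2$, which is false. Hence $D=1$, and $\Gamma_G$ is a line or a circle.

Now all but at most two elements of $\mathbb F_q\setminus\Gamma_G$ are good, so $|B\setminus\Gamma_G|\le2L+2$. In particular, (7) holds with $B$ in place of $A$. Since $B-A\subseteq(-H)\cup\{0\}$, we may repeat the argument with the two sets interchanged. This gives $|A\setminus\Gamma_G|\le2L+2$. ∎

## 6. Applications

### Proof of Theorem 3

We use a standard consequence of Weil's bound. For distinct $a_1,\dots,a_L\in\mathbb F_q$ and cosets $H_1,\dots,H_L$ of $H$,
$$\#\{z\in\mathbb F_q:z+a_i\in H_i\text{ for all }i\}=qM^{-L}+O(L\sqrt q).\tag{8}$$
We may assume that $k=|A|\le|B|$. Taking $L=\min(k,\lceil\log_2q\rceil)$ gives
$$|B|\le qM^{-k}+O(\sqrt q\log q).$$

**Case 1: $k<e^{-n/1000}\sqrt q$.** Since $M\le e^{n/2000}$ and $\log q\le n^2$, we obtain
$$|A+B|\le k|B|\le\big(kM^{1-k}+o(1)\big)|H| .$$
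We have $kM^{1-k}\le\frac34$ unless $k=M=2$.

If $k=M=2$, write $A=\{a,a+c\}$. Every $h\in A+B$ has $h+c\in H$ or $h-c\in H$. As $p$ is odd, the elements $0,c,-c$ are distinct. By (8), there are $q/8+O(\sqrt q)$ elements $h\in H$ with neither property. So $|A+B|\le(\frac34+o(1))|H|$, with asymptotic equality when $B=(H-a)\cap(H-a-c)$.

**Case 2: $k\ge e^{-n/1000}\sqrt q$.** The pair $A,-B$ satisfies (1). For large $C$, Theorem 1 forces $n$ to be even, say $q=r^2$. By Theorem 2, all but $O(\log q)$ elements of $A\cup(-B)$ lie on a line or circle $\Gamma$.

If $\Gamma$ is a line, then $|A+B|=O(r\log q)=o(|H|)$.

If $\Gamma$ is a circle, an affine change of variable turns it into $\Gamma_G$ with $G=xy-1$, and replaces $H$ by a coset. Choose $b_1\in(-B)\cap\Gamma$. Lemma 9 applies with $L=1$ and $Q_1=(\infty,0)$, and gives
$$|A|\le r/M+O(\sqrt r)=(1+o(1))\,r/M .$$
The same bound holds for $|B|$. Hence $|A+B|\le(1+o(1))q/M^2\le(\frac12+o(1))|H|$. ∎

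### Proof of Theorem 4

Let $A$ be a clique not contained in a line. We may assume that $|A|\ge r/2$. By Theorem 2, all but $O(\log q)$ of its elements lie on a line or circle $\Gamma$. Write $\chi(z)=(z^{r-1})^{(r+1)/2}$ for the quadratic character, and note that $\chi=1$ on $\mathbb F_r^*$.

**Case 1: $\Gamma$ is a line.** Since $\Gamma$ contains an edge, an affine automorphism of the graph takes it to $\mathbb F_r=\Gamma_G$, where $G=x-y$. Choose $b_1\in A\setminus\mathbb F_r$.

Suppose that $A\setminus\mathbb F_r$ contains some $b_2\notin\{b_1,b_1^r\}$. Lemma 9, with $Q_i=(b_i,b_i)$, then gives $|A|\le r/4+O(\sqrt r)$, which is false. So $A\setminus\mathbb F_r\subseteq\{b_1,b_1^r\}$.

The elements $a-b_1$ with $a\in\mathbb F_r$ represent each nontrivial class of $\mathbb F_q^*/\mathbb F_r^*$ once. So exactly $(r-1)/2$ of them are squares, and $|A\cap\mathbb F_r|\le(r-1)/2$. Finally, $\chi(b_1-b_1^r)=(-1)^{(r+1)/2}$, so $b_1$ and $b_1^r$ are adjacent only if $r\equiv3\pmod4$. This gives the stated bounds.

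**Case 2: $\Gamma$ is a circle.** After an affine change of variable, $\Gamma=\{z:z^{r+1}=1\}$, and $\chi(a-b)$ takes a constant value $\rho\in\{\pm1\}$ for distinct $a,b\in A$. For distinct $a,b\in\Gamma$ we have $(a-b)^{r-1}=-1/(ab)$, so
$$\chi(a-b)=(-ab)^{(r+1)/2}.$$
Since $|A\cap\Gamma|\ge3$, the sign $a^{(r+1)/2}$ is constant on $A\cap\Gamma$. Thus $|A\cap\Gamma|\le(r+1)/2$ and $\rho=(-1)^{(r+1)/2}$.

Suppose that $A\setminus\Gamma$ contains some $b_1\ne0$, and choose $b_2\in A\cap\Gamma$. Lemma 9, with $G=xy-1$, $Q_1=(b_1,1/b_1)$ and $Q_2=(\infty,0)$, again gives the false bound $|A|\le r/4+O(\sqrt r)$. Hence $A\setminus\Gamma\subseteq\{0\}$.

All elements of $\Gamma$ are squares. So $0\in A$ forces $\rho=1$, that is, $r\equiv3\pmod4$. This gives the stated bounds. ∎
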